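\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Nonuniqueness on a hyperbolic surface]{Nonuniqueness of Leray-Hopf and Yudovich solutions on a complete hyperbolic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The nonunique Navier-Stokes flows found by Chan and Czubak on the hyperbolic plane are driven by a harmonic pressure, and uniqueness returns once such pressures are excluded. We construct a complete surface of curvature $-1$ which carries no such pressures, and on which the unforced Navier-Stokes and Euler equations nevertheless have a continuum of solutions with the same smooth initial velocity. The solutions have bounded vorticity and satisfy the energy equality. Thus both classical uniqueness theorems of two-dimensional hydrodynamics fail on this surface. The cause is the presence of arbitrarily short closed geodesics: we prove that Leray-Hopf solutions are unique on every complete oriented hyperbolic surface without them.
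\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to show that two-dimensional incompressible flow on a complete surface of constant negative curvature need not be determined by its initial velocity, even if the pressure is fixed by the Leray projection, the vorticity is bounded and the energy balance is exact.

We first recall what is known. On a Riemannian manifold $(M,g)$, the Cauchy problem for the Navier-Stokes equations reads
\begin{equation}\label{NS}
\begin{cases}
\partial_t u+\nabla_uu+\nu\mathcal{L}u+\nabla p=0, & \\
\dv u=0, & \\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
and $\nu=0$ gives the Euler equations. The nonnegative operator $\mathcal{L}$ is taken to be the Hodge Laplacian $\Delta_H$, the Bochner Laplacian $\nabla^*\nabla$, or the operator $2\mathrm{Def}^*\mathrm{Def}$ of Ebin and Marsden \cite{EM}. On a surface of curvature $-1$, these act on divergence-free fields as
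\begin{equation}
\mathcal{L}=\Delta_H+c,\qquad c=0,1,2,
\end{equation}
respectively. Our results hold for all three.

In the plane and on closed surfaces there are two basic uniqueness theorems. For $\nu>0$, Leray-Hopf solutions are unique (Ladyzhenskaya \cite{Lad}, Lions and Prodi \cite{LP}). For $\nu=0$, solutions with bounded vorticity $\omega=\curl u$ are unique (Yudovich \cite{Yud}). The first of these fails in $\mathbb{R}^3$ for singular data. This was shown by Albritton, Bru\'e and Colombo \cite{ABC} with a force, and recently without a force by Hou, Wang and Yang \cite{HWY} and by Hou, Qin, Song and Zhang \cite{HQSZ}. The planar counterexamples, such as those of Vishik \cite{Vis} and of Miao, Nie and Ye \cite{MNY}, necessarily lie outside the two uniqueness classes.

Chan and Czubak \cite{CC} discovered that negative curvature can produce nonuniqueness from smooth data. Their solutions on $\mathbb{H}^2$ have the form $F(t)\nabla\Phi$, where $\Phi$ is a harmonic function with finite Dirichlet integral. Khesin and Misio\l ek \cite{KM} traced this to the Hodge decomposition, and Lichtenfelz \cite{Lic} obtained solutions of the same form on the three-dimensional manifold of Anderson \cite{And}. In all these examples the flow is irrotational and $F$ is essentially arbitrary, because the harmonic part of the pressure is left undetermined. The ambiguity can be removed: on $\mathbb{H}^2$, a corrected weak formulation restores uniqueness \cite{CC2}. See \cite{Pie} for well-posedness results on other noncompact manifolds of bounded geometry.

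This leaves the question of whether the equations themselves, with a correctly determined pressure, can be ill-posed on a negatively curved surface. We show that they can.

Let $\mathcal{V}$ be the space of smooth, compactly supported, divergence-free vector fields on $M$, and let $V$ be its closure in $W^{1,2}$. For $\nu>0$, a \emph{Leray-Hopf solution} is a field $u\in L^\infty(0,T;L^2)\cap L^2(0,T;V)$, for all $T>0$, which solves \eqref{NS} weakly against test fields in $\mathcal{V}$ and satisfies
\begin{equation}\label{energy}
\|u(t)\|_{L^2}^2+2\nu\int_0^t\big(\|\omega\|_{L^2}^2+c\|u\|_{L^2}^2\big)\,ds\le\|u_0\|_{L^2}^2 .
\end{equation}
The requirement that $u$ take values in $V$ rules out the solutions $F(t)\nabla\Phi$.

\begin{theorem}\label{thm_1}
There exist a complete, connected, oriented surface $(M^2,g)$ of curvature $-1$ and a smooth divergence-free field $h$ on it, with
\[
h\in W^{k,p},\qquad \curl h\in W^{k,\infty}\qquad\text{for all } k\ge0,\ 1\le p<\infty,
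\]
such that the following holds. Let $\nu\ge0$, $c\in\{0,1,2\}$, $u_*\in\mathcal{V}$ and $T_0>0$. Then \eqref{NS} with $u_0=h+u_*$ has a continuum of global solutions, pairwise distinct on $[0,T_0]$, each of which has these properties:
\begin{enumerate}
\item[(i)] $u$ and all its spatial derivatives are continuous on $[0,\infty)\times M$;
\item[(ii)] $u\in L^\infty(0,\infty;V)$ and $\omega\in L^\infty(0,\infty;L^2\cap L^\infty)$;
\item[(iii)] $\partial_tu$ and $\nabla(p+\frac12|u|^2)$ belong to $L^2(0,T;L^2)$ for every $T$;
\item[(iv)] equality holds in \eqref{energy} for every $t\ge 0$.
\end{enumerate}
Moreover, every divergence-free field in $W^{1,2}$ belongs to $V$, and every harmonic function on $M$ with finite Dirichlet integral is constant.
\end{theorem}

By the last assertion, the mechanism of \cite{CC,KM,Lic} is not available on $M$, and $\partial_t u$ is given by the Leray projection. For $\nu>0$, Theorem \ref{thm_1} gives nonunique Leray-Hopf solutions in dimension two. For $\nu=0$, it gives nonunique solutions with bounded vorticity which conserve energy, something the solutions of \cite{CC,Lic} do not do. The data $h+u_*$ are dense in $V$, and they include fields that are arbitrarily small in any given norm $W^{k,p}$ with $p<\infty$. Pulling the solutions back to $M\times\mathbb{T}^{n-2}$ gives examples on nonpositively curved, locally symmetric manifolds of every dimension $n\geq 3$.

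The surface $M$ is locally isometric to $\mathbb{H}^2$, but it has arbitrarily short closed geodesics. This feature cannot be dispensed with. Vanishing of the injectivity radius is not enough, since our second result allows any number of cusps.

\begin{theorem}\label{thm_2}
Let $M$ be a complete oriented surface of curvature $-1$ on which the lengths of closed geodesics are bounded below by a positive constant. Let $\nu>0$ and $c\in\{0,1,2\}$. Then every $u_0$ in the $L^2$-closure of $\mathcal{V}$ gives rise to exactly one Leray-Hopf solution.
\end{theorem}

We do not decide the question for every surface with arbitrarily short geodesics. We also note that $h$ is unbounded. The nonuniqueness in Theorem \ref{thm_1} originates at infinity and involves no singularity in a compact region.

The idea of the proof is as follows. A short geodesic has a long, thin collar, which supports two harmonic fields: a swirl around the collar and a flux through it. Put a swirl of speed $A$ in the collar, together with a bump of bounded vorticity. The flux carries the bump along the collar like a piston, and the centrifugal force pushes this piston away from the middle, at a rate of order $\sqrt{A}$. Since the fluid is incompressible, the motion of one piston displaces the others. We arrange a sequence of collars, with $A\to\infty$, so that each piston sets off the one in the next wider collar. The total time needed is finite, so the chain reaction can begin at infinity at $t=0$, and it can go in either direction.

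The instability used here is of the centrifugal type studied by Rayleigh. The idea of deriving nonuniqueness from a cascade that runs from small to large scales appears in Palasek's work on a dyadic model \cite{Pal}, and in \cite{CP,HQSZ}. Our implementation is elementary. It uses only the energy and enstrophy bounds and the maximum principle for $\omega$, none of which degenerates as $\nu\to0$.

Section \ref{sec:2} describes $M$, the field $h$ and a family of approximate solutions. In Section \ref{sec:3} we reduce the flow, up to controlled errors, to a system of ordinary differential equations for the pistons. This system is analyzed in Section \ref{sec:4}, where Theorem \ref{thm_1} is proved. Theorem \ref{thm_2} is proved in Section \ref{sec:5}.

\section{The construction of $(M^2,g)$}\label{sec:2}

Our reference for hyperbolic surfaces is \cite[Chapters 3 and 4]{Bus}. For $j\ge99$ put
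\begin{equation}
\ell_j=e^{-j^2},\qquad \epsilon_j=\frac{\ell_{j+1}}{\ell_j}=e^{-2j-1},\qquad \mu_j=(j!)^8,\qquad A_j=\mu_j^2 .
\end{equation}
The indices start this late only to ensure that
\begin{equation}\label{ratio}
\epsilon_jA_{j+1}\le A_j .
\end{equation}

\subsubsection*{The surface}
Take hyperbolic pairs of pants $P_j^+$ and $P_j^-$, $j\ge99$, and glue them along geodesics in the pattern of a ladder. Each geodesic is given a direction of crossing:
\begin{itemize}
\item $\alpha_j$ leads from $P_{j-1}^+$ to $P_j^+$, for $j\ge100$;
\item $\rho_j$ leads from $P_j^+$ to $P_j^-$, for $j\ge99$;
\item $\beta_j$ leads from $P_j^-$ to $P_{j-1}^-$, for $j\ge100$.
\end{itemize}
These three geodesics have length $\ell_j$, and we say that they have \emph{level} $j$. The twist parameters are arbitrary. Each of $P_{99}^\pm$ has one remaining boundary curve. We give it length $1$ and close it with a one-holed torus. The resulting oriented surface is $M$. By the \emph{$j$-th circuit}, $j\geq100$, we mean the loop in the ladder that crosses $\alpha_j$, $\rho_j$, $\beta_j$ forwards and $\rho_{j-1}$ backwards.

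If we stop at $P_N^\pm$ and close these two pants in the same way, we obtain a closed hyperbolic surface $M_N$. Every compact subset of $M$ is identified with a subset of $M_N$ when $N$ is large.

Let $\sigma$ be one of the geodesics $\alpha_j,\beta_j,\rho_j$, and let $\ell$ be its length. Near $\sigma$ the metric is
\begin{equation}
dr^2+w^2d\theta^2,\qquad w=\ell\cosh r,\qquad \theta\in\mathbb{R}/\mathbb{Z}.
\end{equation}
Here $r$ increases in the direction of crossing, and the orthonormal frame $E_r=\partial_r$, $E_\theta=w^{-1}\partial_\theta$ is positively oriented. We mostly use the coordinate $z=\sinh r$, in which the area element is $dA=\ell\,dz\,d\theta$. By the collar theorem, the cylinders $|z|<1/\sinh(\ell/2)$ are embedded and pairwise disjoint. We work in the smaller collars
\[
C_\sigma=\{|z|\le1/\ell\},
\]
which have area $2$. The distance between two different collars is bounded below, so $M$ is complete.

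Write $u=u_rE_r+u_\theta E_\theta$ in $C_\sigma$. A bar denotes the average in $\theta$, taken componentwise, and $\tilde u=u-\bar u$. If $\dv u=0$, then
\begin{equation}\label{means}
\bar u_r=\frac{v_\sigma}{\cosh r},\qquad \bar u_\theta=\frac{\gamma(z)}{\cosh r},\qquad \partial_z\gamma=\bar\omega,
\end{equation}
where the constant $\ell v_\sigma$ is the flux through $\sigma$ and the second equation defines $\gamma$. We have
\begin{equation}\label{poincare}
\ell v_\sigma^2\le\|u\|_{L^2(C_\sigma)}^2,\qquad \int_{C_\sigma}\frac{|\tilde u|}{w}\,dA\le C\|u\|_{W^{1,2}(C_\sigma)} .
\end{equation}
The second bound follows from the Poincar\'e inequality on the circles $r=\mathit{const.}$, which have length $w$.

Put $v_j=v_{\alpha_j}$, with $v_{99}=0$, and with $v_{N+1}=0$ on $M_N$. The net flux out of a compact region vanishes, so
\begin{equation}\label{kirchhoff}
v_{\beta_j}=v_j,\qquad v_{\rho_j}=v_j-\epsilon_jv_{j+1}.
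\end{equation}
The signed sum of the numbers $v_\sigma$ around the $j$-th circuit is therefore
\begin{equation}\label{Lambda}
\Lambda_j=(3+\epsilon_{j-1})v_j-\epsilon_jv_{j+1}-v_{j-1}.
\end{equation}

\subsubsection*{Test fields}
For each circuit we choose a smooth divergence-free field $\phi_j$, supported in its four pairs of pants, which carries unit flux around it. We require that $\phi_j=\pm E_r/w$ in the four collars of the circuit, with the minus sign for $\rho_{j-1}$, and that $\phi_j=0$ in all other collars. In each pair of pants, this amounts to choosing a closed $1$-form that equals $\pm d\theta$ near two of the boundary curves and vanishes near the third.

What remains of a pair of pants after removing the collars depends continuously on the boundary lengths, including in the limit of zero length. These pieces thus form a precompact family. Hence we may choose $\phi_j$ bounded in $C^1$ outside the collars, uniformly in $j$ and $N$. Inside the collars $\curl\phi_j=0$, and altogether $\|\phi_j\|_{W^{1,2}}^2\le C/\ell_j$.

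We write $u^\perp$ for the rotation of $u$ by $\pi/2$, and $\nabla^\perp\psi=(\nabla\psi)^\perp$. The next lemma is the last assertion of Theorem \ref{thm_1}.

\begin{lem}\label{lem_density}
Every divergence-free field $u\in W^{1,2}(TM)$ belongs to $V$. Every harmonic function on $M$ with finite Dirichlet integral is constant.
\end{lem}

\begin{proof}
The field $u^{(j)}=u-\ell_jv_j\phi_j$ has no flux through $\alpha_j$ or $\beta_j$. By \eqref{poincare},
\[
\|u^{(j)}-u\|_{W^{1,2}}\le C\|u\|_{L^2(C_{\alpha_j})}\longrightarrow0 .
\]
On the annulus $|z|\le1$ around each of these two geodesics, $u^{(j)}=\nabla^\perp\psi$ with $\psi$ of mean zero. The Poincar\'e constants of these annuli are bounded. We cut off $\psi$ across the two annuli and set the field equal to zero on the noncompact side. This gives compactly supported divergence-free fields converging to $u$ in $W^{1,2}$, and each of them can be smoothed. Hence $u\in V$.

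If $\Phi$ is harmonic and $\nabla\Phi\in L^2$, then Bochner's formula with a cutoff shows that $\nabla\Phi\in W^{1,2}$. So $\nabla\Phi\in V$. Since gradients in $L^2$ are orthogonal to $\mathcal{V}$, it follows that $\nabla\Phi=0$.
\end{proof}

\subsubsection*{The initial velocity}
Fix $\zeta\in C_c^\infty(-1,1)$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-\frac12,\frac12]$. Fix also a nonzero even function $\chi\in C_c^\infty(-1,1)$ which is nonincreasing on $[0,1]$ and has $\int|\chi'|\le1$. For $j\ge100$ and $|s|\le1$, define a divergence-free field supported in $C_{\alpha_j}$ by
\begin{equation}
h_j^s=\frac{A_j\zeta(\ell_jz)+\chi(z-s)}{\cosh r}\,E_\theta,\qquad\text{and put}\qquad h=\sum_{j\ge100}h_j^0 .
\end{equation}
Then
\begin{equation}\label{curl_h}
\curl h_j^s=A_j\ell_j\zeta'(\ell_jz)+\chi'(z-s).
\end{equation}
As $\partial_r=\sqrt{1+z^2}\,\partial_z$, each covariant derivative of $\curl h_j^s$ is bounded uniformly in $j$ and $s$. Also $|\nabla^kh_j^s|\le C_kA_j/\cosh r$, so that
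\[
\|h_j^s\|_{W^{k,p}}\le C_{k,p}\,A_j\,(j^2\ell_j)^{1/p}.
\]
The right side is summable in $j$. Thus $h$ has the regularity stated in Theorem \ref{thm_1}.

The force on a piston will be expressed by the function
\begin{equation}\label{def_f}
f(x)=\int_{\mathbb{R}}\frac{\chi'(y)}{1+(y+x)^2}\,dy=\int_0^\infty\frac{2z\,[\chi(z-x)-\chi(z+x)]}{(1+z^2)^2}\,dz .
\end{equation}
It is smooth and odd. The first formula gives $|f(x)|\le\min(1,C|x|)$. The second gives $f(x)>0$ for $x>0$, and $f'(0)>0$. Hence there is $c_1\in(0,1]$ such that
\begin{equation}\label{f_lower}
f(x)\ge c_1x\qquad\text{for }0\le x\le2 .
\end{equation}

\subsubsection*{Approximate solutions}
Fix $\nu$, $c$ and $u_*$. For large $N$ and $|s|\le1$, let $u^{N,s}$ be the solution of \eqref{NS} on the closed surface $M_N$ with initial velocity
\begin{equation}\label{approx_data}
u_*+\sum_{100\le j<N}h_j^0+h_N^s .
\end{equation}
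Only the last piston has been displaced. The solution is global and smooth, and it depends continuously on $s$ in $C([0,T];L^2)$; see \cite[Chapter 17]{Tay}. With $Q=p+\frac12|u|^2$, the equations take the form
\begin{align}
\partial_tu+\omega u^\perp+\nabla Q&=\nu(\nabla^\perp\omega-cu),\label{lamb}\\
\partial_t\omega+u\cdot\nabla\omega&=\nu(\Delta\omega-c\omega),\label{vort}
\end{align}
where $\Delta=\dv\nabla$. On $M_N$ we have $\|\nabla u\|_{L^2}^2=\|\omega\|_{L^2}^2+\|u\|_{L^2}^2$. The energy and enstrophy identities and the maximum principle therefore give
\begin{equation}\label{basic}
\|u(t)\|_{W^{1,2}}+\|\omega(t)\|_{L^\infty}+\nu\int_0^\infty\|\nabla\omega\|_{L^2}^2\,dt\le C .
\end{equation}
From here until the end of Section \ref{sec:4}, constants denoted by $C$ or implied by $O(\cdot)$ may depend on $\nu$ and $u_*$, but never on $N$, $s$, $t$ or the level.

\section{Estimates in the collars}\label{sec:3}

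In this section $u=u^{N,s}$ and $0\le t\le1$. Fix $\eta\in C_c^\infty(-1,1)$ with $\int\eta=1$. For each collar define
\begin{equation}
G_\sigma=\int\gamma(z)\eta(z)\,dz,\qquad m_\sigma=\int_{|z|\le1/\ell}\frac{\bar\omega(z)}{1+z^2}\,dz,
\end{equation}
and write $m_j=m_{\alpha_j}$. By \eqref{means} and \eqref{basic},
\begin{equation}\label{gamma_G}
|m_\sigma|\le C,\qquad |\gamma(z)-G_\sigma|\le C(1+|z|).
\end{equation}

\begin{lem}\label{lem_identities}
For $100\le j\le N$, and for every collar $C_\sigma$,
\begin{align}
\langle u,\phi_j\rangle_{L^2}&=\pi\Lambda_j+O(1),\label{id1}\\
\Big(\frac{d}{dt}+c\nu\Big)\langle u,\phi_j\rangle_{L^2}&=\sum_\sigma\pm\,G_\sigma m_\sigma+O(j^2),\label{id2}\\
\Big(\frac{d}{dt}+c\nu\Big)G_\sigma&=O(1+|v_\sigma|).\label{id3}
\end{align}
The sum in \eqref{id2} is the signed sum around the $j$-th circuit.
\end{lem}

\begin{proof}
In a collar of the circuit, \eqref{means} and \eqref{poincare} give
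\[
\int_{C_\sigma}\frac{u_r}{w}\,dA=v_\sigma\int_{|z|\le1/\ell}\frac{dz}{1+z^2}=\pi v_\sigma+O(\ell|v_\sigma|)=\pi v_\sigma+O(1).
\]
The region outside the collars contributes $O(1)$ to $\langle u,\phi_j\rangle_{L^2}$. This proves \eqref{id1}.

Testing \eqref{lamb} with $\phi_j$ shows that the left side of \eqref{id2} equals
\[
-\int\omega\,u^\perp\cdot\phi_j\,dA-\nu\int\omega\curl\phi_j\,dA .
\]
By \eqref{basic}, the second integral is $O(1)$, and so is the part of the first that lies outside the collars. A collar of the circuit contributes, with its sign,
\[
\int_{C_\sigma}\frac{\omega u_\theta}{w}\,dA
=\int_{|z|\le1/\ell}\frac{\bar\omega\,\gamma}{1+z^2}\,dz+\int_{C_\sigma}\frac{\omega\,\tilde u_\theta}{w}\,dA
=G_\sigma m_\sigma+O\big(\log(1/\ell)\big).
\]
Here we used \eqref{gamma_G} for the first term and \eqref{poincare} for the second. This proves \eqref{id2}.

Finally, the average of the $\theta$-component of \eqref{lamb} is
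\[
\partial_t\gamma+c\nu\gamma=-v_\sigma\bar\omega-\cosh r\;\overline{\omega\tilde u_r}+\nu(1+z^2)\partial_z\bar\omega .
\]
Multiply by $\eta$, integrate in $z$, and integrate the last term by parts. Since $dz\,d\theta=\cosh r\;dA/w$, the bounds \eqref{poincare} and \eqref{basic} yield \eqref{id3}.
\end{proof}

\begin{lem}\label{lem_apriori}
For $100\le j\le N$,
\begin{align}
|v_j(t)|&\le C(1+A_jt),\label{v_bound}\\
\pi\Lambda_j(t)&=A_j\int_0^tm_j\,dt'+O(1+A_jt^2).\label{momentum}
\end{align}
\end{lem}

\begin{proof}
Let $(d_j)$ be a positive nondecreasing sequence with $\epsilon_jd_{j+1}\le d_j$. Evaluating \eqref{Lambda} at an index where $|v_j|/d_j$ is largest gives
\begin{equation}\label{dominance}
\max_j\frac{|v_j|}{d_j}\le\max_j\frac{|\Lambda_j|}{d_j}.
\end{equation}
By \eqref{ratio}, we may take $d_j=A_j$, or $d_j=1+A_jt$.

At $t=0$ we have $\langle u,\phi_j\rangle_{L^2}=O(1)$ and $G_{\alpha_j}=A_j+O(1)$, while $G_\sigma=O(1)$ for all other collars. Put $Y(t)=\max_j|v_j(t)|/A_j$. If $\sigma$ has level $j$, then $|v_\sigma|\le2A_jY$ by \eqref{kirchhoff}. So \eqref{id3} gives $|G_\sigma|\le CA_j(1+\int_0^tY)$, and then \eqref{id1} and \eqref{id2} give
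\begin{equation}\label{Lambda_bound}
|\Lambda_j(t)|\le C+CA_jt\Big(1+\int_0^tY\,dt'\Big).
\end{equation}
By \eqref{dominance} with $d_j=A_j$ and Gronwall's inequality, $Y\le C$. Inserting this in \eqref{Lambda_bound} and using $d_j=1+A_jt$ proves \eqref{v_bound}.

Now \eqref{id3} shows that $G_{\alpha_j}=A_j+O(1+A_jt)$, and that $G_\sigma=O(1+A_jt)$ for the other three collars of the circuit. Also $\langle u,\phi_j\rangle_{L^2}=O(1+A_jt)$. Integrating \eqref{id2}, and noting that $j^2t\le1+A_jt^2$, we obtain \eqref{momentum}.
\end{proof}

We define the position of the $j$-th piston by
\begin{equation}
\xi_j(t)=\xi_j(0)+\int_0^tv_j\,dt',\qquad \xi_N(0)=s,\qquad \xi_j(0)=0\quad(j<N).
\end{equation}
The last lemma of this section says that the vorticity bump moves with the piston.

\begin{lem}\label{lem_transport}
Suppose that $u_*$ vanishes on $C_{\alpha_j}$, that $1\le L\le1/(12\ell_j)$, and that $|\xi_j|\le L$ on $[0,t]$. Then
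\[
|m_j(t)-f(\xi_j(t))|\le C\,(L^{-1}+L^2t).
\]
\end{lem}

\begin{proof}
Let $\varphi(z)=\zeta(z/4L)/(1+z^2)$. For $0\le t'\le t$ put
\[
\psi(t',z)=\varphi\big(z+\xi_j(t)-\xi_j(t')\big).
\]
This function is supported in $|z|\le6L\le1/(2\ell_j)$. By \eqref{means}, $\bar u\cdot\nabla z=v_j$, so $\partial_{t'}\psi+\bar u\cdot\nabla\psi=0$. Hence \eqref{vort} gives
\[
\frac{d}{dt'}\iint\omega\psi\,dz\,d\theta=\iint\omega\,\big(\tilde u\cdot\nabla\psi+\nu\Delta\psi-c\nu\psi\big)\,dz\,d\theta .
\]
On the support of $\psi$ we have $|\nabla\psi|\le CL$ and $dz\,d\theta\le CL\,dA/w$. Moreover, $\Delta\psi=\partial_z((1+z^2)\partial_z\psi)$ satisfies $\int|\Delta\psi|\,dz\le CL^2$. By \eqref{poincare} and \eqref{basic}, the right side above is therefore $O(L^2)$.

At $t'=t$, the integral $\iint\omega\psi\,dz\,d\theta$ equals $m_j(t)+O(L^{-1})$, because $\omega$ is bounded. At $t'=0$, formula \eqref{curl_h} shows that it equals
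\[
\int\chi'(y)\,\varphi(y+\xi_j(t))\,dy=f(\xi_j(t)).\qedhere
\]
\end{proof}

\section{The cascade}\label{sec:4}

Let $T_j=j^2/\mu_j$ and $\kappa=c_1/4$. We show that a displacement of the last piston reaches the $j$-th piston by time $T_j$, however large $N$ is.

\begin{prop}\label{prop_cascade}
There is $j_1$, independent of $N$, such that for $s=\pm1$ and $j_1\le j\le N$ the solution $u^{N,s}$ satisfies
\begin{equation}\label{Hj}
s\,\xi_j(T_j)\ge1,\qquad s\,\mu_j\int_0^{T_j}f(\xi_j)\,dt\ge\kappa .
\end{equation}
\end{prop}

\begin{proof}
We treat $s=1$. Since $f$ is odd, the same argument applies for $s=-1$ with all signs reversed. The proof is by downward induction on $j$. Throughout, $j$ is large in terms of constants which do not depend on $N$. Put
\[
K=j^2,\qquad R=\frac{\mu_{j+1}}{\mu_j}=(j+1)^8,\qquad \epsilon=\epsilon_j=e^{-2j-1}.
\]
Use the time variable $\tau=\mu_jt\in[0,K]$, write $x_i(\tau)=\xi_i(t)$, and let a prime denote $d/d\tau$. Thus $x_i'=v_i/\mu_j$, with the convention that $x_{99}'=x_{N+1}'=0$. By \eqref{v_bound},
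\begin{equation}\label{x_bound}
|x_i'|\le C\Big(\frac1{\mu_j}+\frac{A_i}{A_j}\,\tau\Big).
\end{equation}

\smallskip\noindent\textit{Step 1: the reduced equations.}
We claim that, for $100\le i\le\min(j+1,N)$ and $0\le\tau\le K$,
\begin{equation}\label{reduced}
(3+\epsilon_{i-1})x_i'-\epsilon_ix_{i+1}'-x_{i-1}'=\frac{A_i}{\pi A_j}\int_0^\tau f(x_i)+O(\epsilon).
\end{equation}
For these $i$, \eqref{x_bound} gives $|x_i|\le Cj^{20}$. If $i\ge j/2$, Lemma \ref{lem_transport} applies with $L=e^{4j}$ and gives $|m_i-f(\xi_i)|\le Ce^{-4j}$, since $T_j\le e^{-12j}$. If $i<j/2$, then $A_i\le e^{-4j}A_j$, and $m_i$ and $f$ are bounded. In both cases
\[
\frac{A_i}{A_j}\int_0^K|m_i-f(x_i)|\,d\tau\le Cj^{18}e^{-4j}=O(\epsilon).
\]
The error in \eqref{momentum}, divided by $\mu_j$, is $O(j^{20}/\mu_j)=O(\epsilon)$. This proves \eqref{reduced}.

\smallskip\noindent\textit{Step 2: the pistons with $i<j$ hardly move.}
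Let $W$ be the supremum of $|x_i'(\tau)|$ over $i<j$ and $\tau\le K$. For $i<j$ we have $x_i(0)=0$ and $A_i/A_j\le j^{-16}$. So the integral term in \eqref{reduced} is at most $Cj^{-16}K^2W\le W/2$ in absolute value. The term $\epsilon_ix_{i+1}'$ is bounded by $W/2$ if $i<j-1$. If $i=j-1$, it is $O(\epsilon K)$ by \eqref{x_bound}. Therefore $3W\le2W+C\epsilon K$, that is, $W\le C\epsilon K$.

Write $x=x_j$ and $b=3+\epsilon_{j-1}\in[3,4]$. Equation \eqref{reduced} for $i=j$ becomes
\begin{equation}\label{scalar}
b\,x'=\frac1\pi\int_0^\tau f(x)+q,\qquad q=\epsilon\,x_{j+1}'+O(\epsilon K).
\end{equation}
By \eqref{x_bound}, $|q|\le C\epsilon R^2K$, which tends to zero faster than any power of $j$. We must show that $x(K)\ge1$ and $\int_0^Kf(x)\ge\kappa$.

\smallskip\noindent\textit{Step 3: the case $j=N$.}
Here $x(0)=1$. Since $|f|\le1$, we have $|x'|\le\frac12$ on $[0,1]$. So $\frac12\le x\le\frac32$ there, and $\int_0^1f(x)\ge c_1/2$ by \eqref{f_lower}. It follows from \eqref{scalar} that $x'\ge c_1/30$ on $[1,K]$. Both inequalities in \eqref{Hj} hold.

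\smallskip\noindent\textit{Step 4: piston $j+1$ keeps moving.}
From now on $j<N$, and we assume \eqref{Hj} for $j+1$. With $\tau_1=\mu_jT_{j+1}\le2K/R$, this means that
\[
x_{j+1}(\tau_1)\ge1,\qquad R\int_0^{\tau_1}f(x_{j+1})\ge\kappa .
\]
By \eqref{x_bound}, $x_j'=O(K)$ and $\epsilon_{j+1}x_{j+2}'=O(1)$. So \eqref{reduced} for $i=j+1$ reads
\[
(3+\epsilon)\,x_{j+1}'=\frac{R^2}{\pi}\int_0^\tau f(x_{j+1})+O(K).
\]
For $\tau\ge\tau_1$, the integral does not decrease as long as $x_{j+1}>0$, and during that time $x_{j+1}'\ge\kappa R/20$. Hence $x_{j+1}$ stays positive, and this lower bound holds on all of $[\tau_1,K]$. On $[0,\tau_1]$ we have $|x_{j+1}'|\le CRK$ by \eqref{x_bound}. Consequently
\begin{equation}\label{push}
q\ge\delta:=\frac{\kappa\,\epsilon R}{30}\quad\text{on }[\tau_1,K],\qquad\qquad \int_0^{\tau_1}|q|\le C\epsilon K^2 .
\end{equation}

\smallskip\noindent\textit{Step 5: piston $j$ is set off.}
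Now $x(0)=0$. By \eqref{scalar}, \eqref{push} and Gronwall's inequality, $|x|\le C_1\epsilon K^2$ on $[0,\tau_1]$, for some constant $C_1\ge1$. For $\tau\ge\tau_1$, as long as $x\ge-2C_1\epsilon K^2$, we have
\[
\frac1\pi\int_0^\tau f(x)\ge-C\epsilon K^3\ge-\frac\delta2,
\]
because $K^3=j^6$ is much smaller than $R$. During that time $bx'\ge\delta/2$. Thus $x$ is increasing on all of $[\tau_1,K]$, and $x(1)\ge\delta/10$. For $\tau\ge1$, we obtain
\[
4x'(\tau)\ge\frac1\pi\int_1^\tau f(x).
\]
By \eqref{f_lower} and comparison, as long as $x\le1$,
\[
x(\tau)\ge\frac\delta{10}\cosh\Big(\sqrt{c_1/4\pi}\;(\tau-1)\Big).
\]
Hence $x$ reaches $1$ by the time $C\log(1/\delta)\le Cj<K$, and $x(K)\ge1$.

It remains to recover the second inequality of \eqref{Hj} with the same $\kappa$. As $q$ is small, Gronwall's inequality shows that $\sup_{[0,1]}|x|$ and $\int_0^1f(x)$ tend to zero as $j\to\infty$. Also $f(x)>0$ on $[1,K]$. If $\int_0^Kf(x)\ge\pi$, there is nothing to prove. Otherwise \eqref{scalar} gives $x'\le\frac23$ on $[1,K]$, so $x$ spends a time of at least $\frac34$ in the interval $[\frac12,1]$. Then
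\[
\int_0^Kf(x)\ge\frac{3c_1}{8}-o(1)\ge\kappa .
\]
This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_1}]
Fix $j\ge j_1$ with $T_j\le T_0$, and fix $y\in[-1,1]$. For $N>j$, the quantity $\xi_j(T_j)$ is a continuous function of $s$. By Proposition \ref{prop_cascade} and the intermediate value theorem, it equals $y$ for some $s_N\in[-1,1]$. Let $u^N=u^{N,s_N}$. The initial velocities \eqref{approx_data} converge to $h+u_*$ in $L^2$, whatever the values of $s_N$.

\smallskip\noindent\textit{The limit.}
On $M_N$, the fields $\partial_tu^N$ and $\nabla Q^N$ are orthogonal in $L^2$. By \eqref{lamb} and \eqref{basic}, both are bounded in $L^2(0,T;L^2)$ for every $T$. So a subsequence of $u^N$ converges in $C([0,T];L^2_{\mathrm{loc}}(M))$ for every $T$, and the vorticities converge weakly. The limit $u$ solves \eqref{lamb} on $M$ with $u(0)=h+u_*$, and it inherits \eqref{basic}. Together with Lemma \ref{lem_density}, this gives (ii) and (iii).

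The flux through $\alpha_j$ is the pairing of $u$ with a fixed compactly supported field. It therefore passes to the limit, and
\begin{equation}\label{distinct}
\frac1{\ell_j}\int_0^{T_j}\big(\text{flux of $u(t)$ through }\alpha_j\big)\,dt=y .
\end{equation}
Thus different values of $y$ give solutions which differ on $[0,T_0]$.

\smallskip\noindent\textit{Energy equality.}
By (iii), $\frac12\frac{d}{dt}\|u\|_{L^2}^2=\langle\partial_tu,u\rangle_{L^2}$. Every term of \eqref{lamb} lies in $L^2(0,T;L^2)$, and $\omega u^\perp\cdot u=0$ pointwise. Since $u(t)\in V$, we have $\langle\nabla Q,u\rangle_{L^2}=0$. For the same reason, if $\nu>0$, then $\langle\nabla^\perp\omega,u\rangle_{L^2}=-\|\omega\|_{L^2}^2$. This proves (iv).

\smallskip\noindent\textit{Smoothness.}
By \eqref{basic} and interior elliptic estimates, the fields $u^N$ are bounded and log-Lipschitz on each compact set, uniformly in $N$ and $t$. They are also uniformly bounded on the whole complement of the collars. Since the collars are a definite distance apart, particle paths that meet a given compact set stay, for $t\le T$, in a compact set independent of $N$.

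Equation \eqref{vort} now gives a local H\"older bound on $\omega^N$, up to $t=0$. For $\nu=0$ this follows by transport along particle paths, and for $\nu>0$ by local parabolic estimates. Alternating elliptic estimates for $u^N$ with transport or parabolic estimates for $\omega^N$, we bound every spatial derivative of $u^N$ on compact subsets of $[0,\infty)\times M$. Since $u\in C([0,T];L^2)$, property (i) follows.
\end{proof}

\section{Surfaces without short geodesics}\label{sec:5}

In a cusp, the collapse of the metric is as severe as in a collar, and Ladyzhenskaya's inequality for the $L^4$ norm fails. However, no flux can pass through a cusp. This is enough to save the estimate of the nonlinear term.

\begin{lem}\label{lem_trilinear}
Let $M$ be as in Theorem \ref{thm_2}, and write $[u]=\|u\|_{L^2}^{1/2}\|u\|_{W^{1,2}}^{1/2}$. For all $u_1,u_2,u_3\in\mathcal{V}$,
\begin{equation}\label{trilinear}
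\Big|\int(\nabla_{u_1}u_2)\cdot u_3\,dA\Big|\le C\,[u_1]\,\|u_2\|_{W^{1,2}}\,[u_3].
\end{equation}
\end{lem}

\begin{proof}
Remove from $M$ the cusp neighborhoods bounded by horocycles of length $1$. By the thick-thin decomposition and the hypothesis, the injectivity radius is bounded below on what remains. This set is covered, with bounded overlap, by embedded discs of a fixed radius. On each disc, Ladyzhenskaya's inequality $\|u\|_{L^4}\le C[u]$ bounds the integral of $|u_1||\nabla u_2||u_3|$ by the right side of \eqref{trilinear}, with norms taken over the disc.

A cusp has the metric $dr^2+e^{-2r}d\theta^2$, $r\ge0$. Cut it into the annuli $S=\{n\le r\le n+1\}$, whose circumference is comparable to $\lambda=e^{-n}$. As before, write $u=\bar u+\tilde u$. With all norms taken over $S$,
\begin{equation}\label{cusp}
\|\bar u\|_{L^\infty}\le C\lambda^{-1/2}[u],\qquad \|\tilde u\|_{L^2}\le C\lambda^{1/2}[u],\qquad \|\tilde u\|_{L^4}\le C[u].
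\end{equation}
The first bound is the one-dimensional Gagliardo-Nirenberg inequality. The second follows from the Poincar\'e inequality $\|\tilde u\|_{L^2}\le C\lambda\|u\|_{W^{1,2}}$. For the third, apply Ladyzhenskaya's inequality on pieces of diameter comparable to $\lambda$. This gives
\[
\|\tilde u\|_{L^4}^2\le C\|\tilde u\|_{L^2}\big(\|\nabla\tilde u\|_{L^2}+\lambda^{-1}\|\tilde u\|_{L^2}\big),
\]
and the Poincar\'e inequality controls the last term.

A field in $\mathcal{V}$ has no flux through the horocycles of a cusp, so its average is tangent to them. Hence $\nabla_{\bar u_1}\bar u_2$ is radial, and
\[
\int_S(\nabla_{\bar u_1}u_2)\cdot\bar u_3\,dA=\int_S(\nabla_{\bar u_1}\bar u_2)\cdot\bar u_3\,dA=0 .
\]
The rest of $\int_S(\nabla_{u_1}u_2)\cdot u_3\,dA$ is bounded by
\[
\|\nabla u_2\|_{L^2}\big(\|\tilde u_1\|_{L^4}\|\tilde u_3\|_{L^4}+\|\bar u_1\|_{L^\infty}\|\tilde u_3\|_{L^2}+\|\tilde u_1\|_{L^2}\|\bar u_3\|_{L^\infty}\big).
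\]
By \eqref{cusp}, this gives \eqref{trilinear} on $S$, with a constant independent of $\lambda$. Summing over all discs and annuli with H\"older's inequality proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_2}]
Given Lemma \ref{lem_trilinear}, the argument of Lions and Prodi applies; see \cite[Chapter III]{Tem}. Existence follows from the Galerkin method. The trilinear form in \eqref{trilinear} extends to $V$ and is skew in its last two arguments. So every Leray-Hopf solution has $\partial_tu\in L^2(0,T;V^*)$, and it may be tested with any element of $L^2(0,T;V)$.

Let $U$ be the difference of two solutions with the same initial velocity, and let $u$ be one of them. On $V$ we have $\|\curl U\|_{L^2}^2=\|U\|_{W^{1,2}}^2-2\|U\|_{L^2}^2$. Therefore
\[
\frac12\frac{d}{dt}\|U\|_{L^2}^2+\nu\|U\|_{W^{1,2}}^2\le2\nu\|U\|_{L^2}^2+C\|u\|_{W^{1,2}}\|U\|_{L^2}\|U\|_{W^{1,2}} .
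\]
Since $\|u\|_{W^{1,2}}^2$ is integrable in time, Young's and Gronwall's inequalities give $U=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier-Stokes equations}, Ann. of Math. \textbf{196} (2022), 415--455.

\bibitem{And} M. T. Anderson, \emph{$L^2$ harmonic forms and a conjecture of Dodziuk-Singer}, Bull. Amer. Math. Soc. \textbf{13} (1985), 163--165.

\bibitem{Bus} P. Buser, \emph{Geometry and spectra of compact Riemann surfaces}, Birkh\"auser, 1992.

\bibitem{CC} C. H. Chan and M. Czubak, \emph{Non-uniqueness of the Leray-Hopf solutions in the hyperbolic setting}, Dyn. Partial Differ. Equ. \textbf{10} (2013), 43--77.

\bibitem{CC2} C. H. Chan and M. Czubak, \emph{Remarks on the weak formulation of the Navier-Stokes equations on the 2D hyperbolic space}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 655--698.

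\bibitem{CP} M. P. Coiculescu and S. Palasek, \emph{Non-uniqueness of smooth solutions of the Navier-Stokes equations from critical data}, preprint, 2025.

\bibitem{EM} D. G. Ebin and J. Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{A viscous cascade construction of nonunique Leray-Hopf solutions to the unforced 3D Navier-Stokes equations}, arXiv:2611.06117.

\bibitem{HWY} T. Y. Hou, Y. Wang and C. Yang, \emph{Nonuniqueness of Leray-Hopf solutions to the unforced incompressible 3D Navier-Stokes equation}, arXiv:2509.25116.

\bibitem{KM} B. Khesin and G. Misio\l ek, \emph{Euler and Navier-Stokes equations on the hyperbolic plane}, Proc. Natl. Acad. Sci. USA \textbf{109} (2012), 18324--18326.

\bibitem{Lad} O. A. Ladyzhenskaya, \emph{Solution ``in the large'' of the nonstationary boundary value problem for the Navier-Stokes system with two space variables}, Comm. Pure Appl. Math. \textbf{12} (1959), 427--433.

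\bibitem{Lic} L. A. Lichtenfelz, \emph{Nonuniqueness of solutions of the Navier-Stokes equations on negatively curved Riemannian manifolds}, arXiv preprint, 2015.

\bibitem{LP} J.-L. Lions and G. Prodi, \emph{Un th\'eor\`eme d'existence et unicit\'e dans les \'equations de Navier-Stokes en dimension 2}, C. R. Acad. Sci. Paris \textbf{248} (1959), 3519--3521.

\bibitem{MNY} C. Miao, Y. Nie and W. Ye, \emph{Non-uniqueness of smooth solutions to the Navier-Stokes equations on torus $\mathbb{T}^2$}, arXiv:2602.19074.

\bibitem{Pal} S. Palasek, \emph{Non-uniqueness in the Leray-Hopf class for a dyadic Navier-Stokes model}, preprint, 2024.

\bibitem{Pie} V. Pierfelice, \emph{The incompressible Navier-Stokes equations on non-compact manifolds}, J. Math. Fluid Mech. \textbf{19} (2017), 577--617.

\bibitem{Tay} M. E. Taylor, \emph{Partial differential equations III: Nonlinear equations}, 2nd ed., Springer, 2011.

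\bibitem{Tem} R. Temam, \emph{Navier-Stokes equations: Theory and numerical analysis}, 3rd ed., North-Holland, 1984.

\bibitem{Vis} M. Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid, Parts I and II}, arXiv:1805.09426 and arXiv:1805.09440.

\bibitem{Yud} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.

\end{thebibliography}

\end{document}
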